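# The sharp Hölder exponent for the complex Monge–Ampère equation with $L^p$ density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain of finite type $m$ in the sense of Baracco, Khanh, Pinton and Zampieri. We consider the complex Monge–Ampère equation with $C^\alpha$ boundary values and $L^p$ density, $1/p+1/q=1$. We prove that the solution is Hölder continuous with exponent $\min\{\alpha/m,\,2/(nq)\}$ whenever this number is less than $1$. Both terms are optimal. The same method gives the endpoint exponent $2/(nq)$ on compact Kähler manifolds when $(n,p)\neq(2,\infty)$, a question left open by Hu and Zhou.

## 1. Introduction

Throughout, $n\ge2$, $1<p\le\infty$, $1/p+1/q=1$, and
$$\gamma=\frac{2}{nq}.$$
We abbreviate plurisubharmonic to psh. The Bedford–Taylor measure $\mathrm{MA}(u)$ is the multiple of $(dd^cu)^n$ that equals $\det(u_{j\bar k})\,dV$ for smooth $u$. On a bounded domain $\Omega\subset\mathbb C^n$ we study the problem
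$$u\in \mathrm{PSH}(\Omega)\cap C(\overline\Omega),\qquad \mathrm{MA}(u)=f\,dV,\qquad u|_{\partial\Omega}=\varphi, \tag{1.1}$$
where $0\le f\in L^p(\Omega)$ and $\varphi\in C^\alpha(\partial\Omega)$, $0<\alpha\le 2$. The last condition means that $\varphi$ is the restriction of a function of class $C^{0,\alpha}$ if $\alpha\le1$, and of class $C^{1,\alpha-1}$ if $\alpha>1$.

Let $d(z)=\operatorname{dist}(z,\partial\Omega)$ and $m\ge2$. Our hypothesis on the domain is:

> $(P_m)$ There is $\rho\in C(\overline\Omega)$ such that $\rho-|z|^2$ is psh and $-Cd^{2/m}\le\rho\le0$.

Strongly pseudoconvex domains satisfy $(P_2)$. The $C^2$ pseudoconvex domains of finite type $m$ considered in [BKPZ] satisfy $(P_m)$. This is [BKPZ, (1.3)], and it is the form in which the type is used there.

### Previous results

For the Dirichlet problem the following exponents were known.

* Guedj, Kołodziej and Zeriahi [GKZ] obtained every exponent below $2/(nq+1)$ when $\Omega$ is strongly pseudoconvex, $\varphi\in C^{1,1}$, and $f$ is bounded near $\partial\Omega$.
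* On domains of finite type $m$, Baracco, Khanh, Pinton and Zampieri [BKPZ] obtained $\min\{\alpha/m,\gamma'\}$ for every $\gamma'<\frac{2}{m(nq+1)}$. Charabati [Ch] and Hong and Thuy [HT] proved Hölder continuity on non-smooth domains.
* On smooth strongly pseudoconvex domains, Hu and Zhou [HZ1] improved the exponent to $\min\{b,(1+b)\gamma'\}$ for every $\gamma'<1/(nq+1)$. Here $b$ is explicit, with $b\le\alpha/2$ and $b<1/(q+1)$.

On compact Kähler manifolds, every exponent below $2/(nq+1)$ was obtained in [DD+]. Very recently Hu and Zhou [HZ2] obtained every exponent below $2/(nq)$, and they report that McCleerey has announced the same estimate. Examples going back to Pliś [Pl, GKZ, DD+] exclude exponents above $2/(nq)$. The exponent $2/(nq)$ itself is stated to be open in [HZ2].

### New results

**Theorem A.** *Let $\Omega$ be a bounded domain with $C^1$ boundary satisfying $(P_m)$, and put*
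$$\beta=\min\Big\{\frac\alpha m,\ \frac2{nq}\Big\}.$$
*If $\beta<1$, the solution of (1.1) satisfies*
$$\|u\|_{C^{\beta}(\overline\Omega)}\le C\big(\|\varphi\|_{C^\alpha}+\|f\|_{p}^{1/n}\big),\qquad C=C(\Omega,m,\alpha,p).$$
*The only case with $\beta=1$ is $n=m=\alpha=2$, $p=\infty$. There $u$ has modulus of continuity $O(t\log(1/t))$.*

*If $m<n$ or $p=\infty$, no regularity of $\partial\Omega$ is needed.*

For no choice of $(n,m,\alpha,p)$ can $\beta$ be increased (Proposition 6.1). Compared with [BKPZ], the exponent due to the density loses the factor $1/m$, has $nq$ in place of $nq+1$, and is attained. The theorem is new already for the ball with $\varphi=0$.

**Theorem B.** *Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$, and let $(n,p)\ne(2,\infty)$. Let $u$ be a bounded $\omega$-psh function with $\sup u=0$ and $(\omega+dd^cu)^n=f\omega^n$, where $f\in L^p$. Then*
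$$\|u\|_{C^{2/(nq)}(X)}\le C(X,\omega,p,\|f\|_p).$$

We do not decide whether Lipschitz continuity holds in the exceptional cases of these two theorems.

Both proofs rest on a new stability estimate. For a unit vector $e\in\mathbb C^n$, let $\Delta_e$ denote the distributional Laplacian along the complex lines parallel to $e$.

**Theorem C.** *Let $u,v$ be continuous psh functions on an open set $U\subset B(0,R)\subset\mathbb C^n$, with $D=\{u<v\}\Subset U$. Suppose that on $D$ we have $\mathrm{MA}(u)=f\,dV$ and $\Delta_ev\ge\lambda>0$. Then*
$$\lambda\,\Big(\sup_U\,(v-u)_+\Big)^{nq-1}\le C(n,p,R)\,\|f\|_{L^p(D)}^{q}.$$

There is no $\varepsilon$-loss in the exponents. We apply the estimate to an average of $u$ whose Laplacian is automatically large wherever the average is far above $u$.

Comparing $u$ with a regularization by means of a stability estimate is the scheme of [GKZ]. The induction on dimension in Lemma 3.1 adapts, to pairs of psh functions, the slice energies of Åhag, Cegrell, Kołodziej, Pham and Zeriahi [ACKPZ]; see also [BB]. Other borrowed ideas are credited where they are used.

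## 2. Standard facts

We use the following facts about bounded psh functions [BT, Ko2].

* $\mathrm{MA}(u+v)\ge \mathrm{MA}(u)+\mathrm{MA}(v)$.
* $\mathrm{MA}$ is weakly continuous under locally uniform convergence, and satisfies the Chern–Levine–Nirenberg inequalities.
* (Comparison principle.) If $\mathrm{MA}(v)\ge \mathrm{MA}(u)$ on a bounded open set and $\limsup(v-u)\le0$ at its boundary, then $v\le u$.

We also use two existence theorems.

* [Bl] Problem (1.1) is solvable for continuous $\varphi$ and $0\le f\in C(\overline\Omega)$ if $\Omega$ is B-regular, that is, if every boundary point $\zeta$ has a psh peak function. Under $(P_m)$, the function $\rho-|z-\zeta|^2$ is one.
* [Ko1] On a ball, for $0\le g\in L^p$, there is a continuous psh function $U_g$ with zero boundary values, $\mathrm{MA}(U_g)=g\,dV$, and $|U_g|\le C\|g\|_p^{1/n}$.

These give solvability of (1.1) under $(P_m)$. Take a ball containing $\overline\Omega$, and extend densities by zero. Choose $0\le f_k\in C(\overline\Omega)$ converging to $f$ in some $L^r$, $r>1$. By comparison, the corresponding solutions satisfy $|u_k-u_l|\le|U_{|f_k-f_l|}|$. Hence they converge uniformly to a solution, which is unique.

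Write $w_f$ for the solution of (1.1) with $\varphi=0$. Comparison gives
$$-C\|f\|_p^{1/n}\le w_f\le0,\qquad w_{f+g}\ge w_f+w_g. \tag{2.1}$$

## 3. Proof of Theorem C

In the next two lemmas, $u,v$ are continuous psh functions on an open set $U\subset B(0,R)$, and we assume that
$$D_t:=\{u<v-t\}\Subset U\qquad\text{for all }t>0.$$
Write $z=(z_1,z')$. Let $\mu(t,z')$ be the mass of $\Delta u(\cdot,z')$ on the slice $\{z_1:(z_1,z')\in D_t\}$. Such slice masses, in any dimension, are lower semicontinuous in the parameters by weak continuity. In particular they are measurable.

**Lemma 3.1 (slicing).** *For $1\le N<\infty$ and $t,\tau>0$,*
$$\int_{\mathbb C^{n-1}}\mu\big(t+(n-1)\tau,z'\big)^N\,dV(z')\le C(n,N,R)\Big(\tau^{1-n}\int_{D_t}\mathrm{MA}(u)\Big)^N .$$

*Proof.* Consider the same situation in $\mathbb C^j$, $j\ge2$. Let $\nu(t,\zeta)$ be the Monge–Ampère mass of $u|_{\{z_j=\zeta\}}$ on $D_t\cap\{z_j=\zeta\}$. We claim that
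$$\int_{\mathbb C}\nu(t+\tau,\zeta)^N\,dA(\zeta)\le C\Big(\tau^{-1}\int_{D_t}(dd^cu)^j\Big)^N. \tag{3.1}$$
The lemma follows by applying (3.1) to the slices of dimensions $2,\dots,n$ and integrating successively in $z_2,\dots,z_n$.

Put $w=\max(u,v-t-\tau/2)$ and $\psi=w-u$. Then $\psi\ge0$ is continuous, has compact support in $D_t$, and satisfies $\psi\ge\tau/2$ on $D_{t+\tau}$. The positive closed current
$$T=\sum_{i=0}^{j-1}(dd^cu)^i\wedge(dd^cw)^{j-1-i}$$
satisfies $dd^c(\psi T)=(dd^cw)^j-(dd^cu)^j$.

Let $0\le g\in C_c^\infty(\{|\zeta|<R\})$ and set
$$G(\zeta)=\frac1{2\pi}\int\log\frac{|\zeta-\xi|}{2R}\,g(\xi)\,dA(\xi).$$
Then $\Delta G=g$. Hölder's inequality gives $-C\|g\|_{N'}\le G\le0$ on $\{|\zeta|<R\}$, where $N'$ is conjugate to $N$. Regard $G$ as a smooth psh function of $z_j$. Since $\psi T$ has compact support in $D_t$,
$$\begin{aligned}\int\psi\,dd^cG\wedge(dd^cu)^{j-1}&\le\int\psi\,dd^cG\wedge T=\int_{D_t}G\,\big[(dd^cw)^j-(dd^cu)^j\big]\\&\le C\|g\|_{N'}\int_{D_t}(dd^cu)^j .\end{aligned}$$

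Up to a positive dimensional constant, the left side equals $\int gI\,dA$, where
$$I(\zeta)=\int\psi(\cdot,\zeta)\,\big(dd^cu(\cdot,\zeta)\big)^{j-1}.$$
For smooth $u$ this is Fubini's theorem. In general, mollify $u$ while keeping $\psi$ fixed. The mollifications converge uniformly near $\operatorname{supp}\psi$, so the left side and each $I(\zeta)$ converge. The Chern–Levine–Nirenberg inequality bounds the slice integrals uniformly, and dominated convergence applies.

By duality, $\|I\|_N\le C\int_{D_t}(dd^cu)^j$. Since $\tau\,\nu(t+\tau,\zeta)\le CI(\zeta)$, this proves (3.1). ∎

**Lemma 3.2 (one variable).** *Fix $z'$ and $t,\tau>0$. As a function of $z_1$, let*
$$h=\min\{1,(v-u-t)_+/\tau\},$$
*extended by zero to $\mathbb C$. Then $h\in W^{1,2}(\mathbb C)$, $h=0$ off the slice of $D_t$, $h=1$ on the slice of $D_{t+\tau}$, and*
$$\tau\int|\nabla h|^2\,dA+\int h\,\Delta v\le\mu(t,z'). \tag{3.2}$$

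*Proof.* Continuous subharmonic functions lie in $W^{1,2}_{\rm loc}$. So $h$ is a continuous $W^{1,2}$ function with compact support in the slice of $U$. We may therefore integrate by parts, by mollifying $h$:
$$\tau\int|\nabla h|^2\,dA=\int\nabla h\cdot\nabla(v-u)\,dA=\int h\,\Delta u-\int h\,\Delta v.$$
Finally, $\int h\,\Delta u\le\mu(t,z')$. ∎

The next lemma is a De Giorgi iteration. Its conclusion does not depend on the initial size of $V$.

**Lemma 3.3.** *Let $p<\infty$, $k\in\{0,1\}$ and $b,F>0$. Let $V:(0,\infty)\to[0,\infty)$ be bounded and nonincreasing. Suppose that, for both $N=1$ and $N=2q$,*
$$V(t+\tau)\le b\,\tau^k\big(F\tau^{-n}V(t)^{1/q}\big)^N\qquad(t,\tau>0). \tag{3.3}$$
*Then $V(t)=0$ whenever $t^{nq-k}\ge C(n,p)\,bF^q$.*

*Proof.* Define $\tau_0$ by $\tau_0^{nq-k}=bF^q$. Replacing $V(t)$ by $V(\tau_0t)/(b\tau_0^k)$ reduces the lemma to the case $b=F=1$.

Put $a=(n-k)p$ and $A=\sup_{0<t\le1}t^aV(t)<\infty$. The case $N=1$ gives, for $t\le1$,
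$$V(t)\le(t/2)^{-a/p}\,V(t/2)^{1/q}\le(t/2)^{-a}A^{1/q}.$$
Thus $A\le2^aA^{1/q}$, and so $V(1)\le A\le A_0:=2^{ap}$.

The case $N=2q$ reads $V(t+\tau)\le\tau^{-c}V(t)^2$, with $c=2nq-k$. Set $t_0=1$ and $t_{i+1}=t_i+(2^{1-i}A_0)^{1/c}$. By induction, $V(t_i)\le2^{-i}A_0$. The $t_i$ increase to a finite limit, bounded in terms of $n$ and $p$, and $V$ vanishes there. ∎

**Proof of Theorem C.** After a unitary change of coordinates, $e=e_1$. Put $F=\|f\|_{L^p(D)}$. If $F=0$, then $D$ is empty by comparison. So assume $0<F<\infty$.

*Case $p=\infty$.* Choose $\varepsilon$ with $\varepsilon^{n-1}\lambda/4=F$, and set $\tilde v=v+\varepsilon(|z|^2-R^2)$. Expand $\mathrm{MA}(\tilde v)$ and keep only the term linear in $v$. On $D$ this gives
$$\mathrm{MA}(\tilde v)\ge\varepsilon^{n-1}\sum_j v_{j\bar j}\ge F\,dV.$$
Also $\tilde v\le u$ on $\partial D$. By comparison, $v-u\le\varepsilon R^2$, which is the assertion.

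*Case $p<\infty$.* Let $h$ be as in Lemma 3.2. Since $\int h\,\Delta v\ge\lambda\int h^2\,dA$, inequality (3.2) gives
$$\int h^2\,dA\le\frac{\mu(t,z')}{\lambda},\qquad\int|\nabla h|^2\,dA\le\frac{\mu(t,z')}{\tau}.$$
The Gagliardo–Nirenberg inequality in the plane states that, for $N\ge1$,
$$\int h^{2N}\,dA\le C_N\int h^2\,dA\;\Big(\int|\nabla h|^2\,dA\Big)^{N-1}.$$
So the slice of $D_{t+\tau}$ has area at most $C\lambda^{-1}\tau^{1-N}\mu(t,z')^N$.

Replace $t$ by $t+(n-1)\tau$, integrate in $z'$, and apply Lemma 3.1. With $V(t)=\operatorname{vol}(D_t)$ we get
$$V(t+n\tau)\le C\lambda^{-1}\tau\Big(\tau^{-n}\int_{D_t}f\,dV\Big)^N\le C\lambda^{-1}\tau\big(F\tau^{-n}V(t)^{1/q}\big)^N .$$
After replacing $\tau$ by $\tau/n$, this is (3.3) with $k=1$ and $b=C/\lambda$. By Lemma 3.3, the open set $D_t$ is empty when $t^{nq-1}\ge CF^q/\lambda$. ∎

## 4. From the boundary to the interior

Fix a unit vector $e$. For a continuous psh function $u$, define
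$$M_su(z)=\frac1{2\pi}\int_0^{2\pi}u\big(z+s\exp(i\vartheta)\,e\big)\,d\vartheta,$$
$$\Lambda_su(z)=\frac2\pi\int_{|\xi|<1}u(z+s\xi e)\log\frac1{|\xi|}\,dA(\xi)=\int_0^1M_{rs}u(z)\,4r\log\frac1r\,dr .$$
The kernel has mass one, and $\Lambda_su$ is continuous and psh. Since $M_ru$ increases with $r$,
$$0\le c_0\,(M_{s/2}u-u)\le\Lambda_su-u\le M_su-u, \tag{4.1}$$
where $c_0=\int_{1/2}^14r\log(1/r)\,dr>0$.

The Laplacian of $\frac2\pi\log^+(1/|\xi|)$ is four times the difference between normalized arc length on the unit circle and the Dirac mass at $0$. Hence
$$\Delta_e\Lambda_su=\frac4{s^2}(M_su-u)\ge\frac4{s^2}(\Lambda_su-u). \tag{4.2}$$

**Proposition 4.1.** *Let $\Omega$ be any bounded domain and let $0<\beta\le\gamma$. Let $u\in\mathrm{PSH}(\Omega)\cap C(\overline\Omega)$ satisfy $\mathrm{MA}(u)=f\,dV$ with $\|f\|_p\le1$, and*
$$|u(z)-u(\zeta)|\le|z-\zeta|^\beta\qquad(z\in\overline\Omega,\ \zeta\in\partial\Omega). \tag{4.3}$$
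*If $\beta<1$, then $|u(z)-u(y)|\le C|z-y|^\beta$ on $\overline\Omega$. If $\beta=1$, the same holds with an extra factor $\log(2+|z-y|^{-1})$. Here $C=C(n,p,\beta,\operatorname{diam}\Omega)$.*

*Proof. Step 1: circle means.* On $U=\{z\in\Omega:d(z)>s\}$ put $v=\Lambda_su-5s^\beta$. By (4.3), $v\le u$ where $d\le2s$. So $D=\{u<v\}\Subset U$. By (4.2), $\Delta_ev\ge20s^{\beta-2}$ on $D$. Theorem C gives
$$v-u\le Cs^{(2-\beta)/(nq-1)}\le Cs^\beta,$$
where the last step uses $nq\beta\le2$. By (4.1), for every direction $e$,
$$0\le M_ru-u\le Cr^\beta\quad\text{on }\{d>2r\}. \tag{4.4}$$

*Step 2: a standard dyadic argument.* Let $z\in\Omega$, $\delta=d(z)$, and $y=z+te\in\overline\Omega$ with $t>0$. If $t\ge\delta/8$, apply (4.3) to $z$ and to $y$, with $\zeta$ a boundary point nearest to $z$.

Suppose $t<\delta/8$. Put $g(\xi)=u(z+\xi e)$ for $|\xi|<\delta$. Let $\theta_r$ be a standard radial mollifier on $\mathbb C$ supported in $\{|\xi|\le r\}$, where $r\le\delta/8$. By (4.4), $|\theta_r*g-g|\le Cr^\beta$ on $\{|\xi|\le\delta/2\}$. Put $g_r=\theta_r*\theta_r*g$, so that
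$$g_r-g_{r/2}=(\theta_r+\theta_{r/2})*(\theta_r*g-\theta_{r/2}*g).$$
On $\{|\xi|\le\delta/4\}$ we obtain
$$|g_r-g|\le Cr^\beta,\qquad|\nabla(g_r-g_{r/2})|\le Cr^{\beta-1},\qquad|\nabla g_{\delta/8}|\le C\delta^{\beta-1}.$$
The last bound holds because $\operatorname{osc}g\le C\delta^\beta$, by (4.3).

Choose $r=2^{-i}\delta/8\in[t,2t)$ and sum over the dyadic scales between $r$ and $\delta/8$. This gives $|\nabla g_r|\le Ct^{\beta-1}$ if $\beta<1$, and $|\nabla g_r|\le C\log(2+1/t)$ if $\beta=1$. The proposition follows from
$$|g(t)-g(0)|\le Cr^\beta+t\sup_{|\xi|\le\delta/4}|\nabla g_r|.\qquad∎$$

## 5. The boundary estimate

In this section $\partial\Omega$ is $C^1$, $(P_m)$ holds, and $p<\infty$, so $\gamma<1$. We show that $|w_f|\le C\|f\|_p^{1/n}d^\gamma$, whatever the value of $m$.

**Lemma 5.1 (density in a boundary layer).** *If $f=0$ on $\{d>s\}$, then $|w_f|\le Cs^\gamma\|f\|_p^{1/n}$.*

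*Proof.* By (2.1) we may assume that $s$ is small and $F=\|f\|_p>0$. Put $L=4\sqrt n$. Let $S_j$ be the Borel set of those $z\in\Omega$ for which
$$\operatorname{area}\{\xi\in\mathbb C:\ |\xi|<Ls,\ z+\xi e_j\notin\Omega\}\ge s^2 .$$

The sets $S_1,\dots,S_n$ cover $\{d\le s\}$. To see this, let $\zeta$ be a boundary point nearest to $z$, with outer unit normal $\nu$. Choose $j$ with $|\nu_j|\ge n^{-1/2}$. The set of $\xi$ with $|\xi|<Ls$ and $\operatorname{Re}(\xi\bar\nu_j)>2s$ contains a disc of radius $s$. For such $\xi$, the point $y=z+\xi e_j$ satisfies
$$\operatorname{Re}\langle y-\zeta,\nu\rangle\ge s,\qquad|y-\zeta|\le(L+1)s.$$
Since $\partial\Omega$ is compact and $C^1$, we have $y\notin\Omega$ for all small $s$, uniformly in $z$.

By (2.1) it therefore suffices to treat the case in which $f$ vanishes off one of these sets, say $S_1$. Use Lemmas 3.1 and 3.2 with $u=w_f$ and $v=0$, and put $V(t)=\operatorname{vol}(D_t\cap S_1)$.

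Fix $z'$, and choose a maximal $s$-separated subset of the slice of $S_1$. The discs $Q_i$ of radius $Ls$ centered at its points cover that slice and have bounded overlap. The function $h$ of Lemma 3.2 vanishes on a subset of $Q_i$ of area at least $s^2$. So the Sobolev–Poincaré inequality gives
$$\int_{Q_i}h^{2N}\,dA\le Cs^2\Big(\int_{Q_i}|\nabla h|^2\,dA\Big)^N .$$
Sum over $i$, using $N\ge1$ and (3.2). The slice of $D_{t+\tau}\cap S_1$ then has area at most $Cs^2(\mu(t,z')/\tau)^N$.

Now $\int_{D_t}f\,dV\le FV(t)^{1/q}$. As in the proof of Theorem C, Lemma 3.1 gives (3.3), this time with $k=0$ and $b=Cs^2$. Hence $V(t)=0$ for $t=Cs^\gamma F^{1/n}$. For this $t$ we have $\mathrm{MA}(w_f)=0$ on $D_t$ and $w_f=-t$ on $\partial D_t$. By comparison, $D_t$ is empty. ∎

The next lemma says that the Diederich–Fornæss index, in its weak form, equals one. For smooth boundaries this is known; see [Si] and [Ha, Corollary 1.4]. We give a proof for $C^1$ boundaries, using inward translations in the spirit of [De].

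**Lemma 5.2.** *For every $0<\eta<1$ there are $d_0,C>0$ and a psh function $\sigma$ on $\{z\in\Omega:d(z)<d_0\}$ with $C^{-1}d^\eta\le-\sigma\le Cd^\eta$.*

*Proof.* Fix $a\in(\eta,1)$ and $\kappa\in(0,1/2)$ with $3\kappa^{1-a}<\log(3/2)$.

*Local construction.* Take a boundary point as origin. In suitable unitary coordinates, $\Omega$ is given near $0$ by
$$\delta(z):=\operatorname{Re}z_n-g(z_1,\dots,z_{n-1},\operatorname{Im}z_n)>0,$$
where $g\in C^1$ and $dg(0)=0$. Near $0$ the function $\delta$ is comparable to $d$, and $\delta(z+te_n)=\delta(z)+t$ for real $t$.

Let $r(z)$ be the radius of the largest disc in $\Omega$ centered at $z$ in the direction $e_n$. The domain is hyperconvex, hence pseudoconvex, so $-\log r$ is psh. Since $dg(0)=0$, we have $e^{-\kappa}\delta\le r\le\delta$ near $0$.

Choose a small $t_0>0$. For $z\in\Omega$ near $0$ and $0<t\le t_0$, the psh functions
$$\psi_t(z)=t^a\Big(\log\frac t{r(z+te_n)}-2\kappa\Big)$$
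satisfy
$$t^a\big(\log(1+\delta/t)+\kappa\big)\le-\psi_t\le t^a\big(\log(1+\delta/t)+2\kappa\big).$$
Shrink the neighborhood so that $\delta<\kappa t_0$, and set $\sigma_0(z)=\sup_{\delta(z)\le t\le t_0}\psi_t(z)$. Then
$$\kappa\,\delta^a\le-\sigma_0\le3\kappa^{1-a}\delta^a,$$
where the second inequality comes from taking $t=\delta/\kappa$.

For $\delta\le t\le2\delta$ we have $-\psi_t\ge\delta^a\log(3/2)$, so these values of $t$ do not contribute to the supremum. Near any given point $y$, the supremum may therefore be taken over the fixed compact interval $[\frac32\delta(y),t_0]$. The family is jointly upper semicontinuous in $(z,t)$, so $\sigma_0$ is psh.

*Patching.* We now have finitely many balls $B_j$ covering $\partial\Omega$, and psh functions $\sigma_j$ on $\Omega\cap3B_j$ with $C_0^{-1}d^a\le-\sigma_j\le C_0d^a$. Put $\theta=\eta/a$, and choose $K>1$ with
$$C_0^{-\theta}K^{1-\theta}>C_0^\theta\,2^{1-\theta}.$$
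Take smooth functions $k_j\ge1$ with $k_j=1$ on $B_j$ and $k_j=K$ off $2B_j$. For large $A$, all the functions $\chi_j=A\rho-k_j$ are psh. Choose $d_0$ so that $\{d<d_0\}\subset\bigcup B_j$ and $A|\rho|\le1$ on $\{d<d_0\}$.

The function $-(-x)^\theta(-y)^{1-\theta}$ is convex and increasing in each variable for $x,y<0$. Hence
$$\tilde\sigma_j=-(-\sigma_j)^\theta(-\chi_j)^{1-\theta}$$
is psh on $\Omega\cap 3B_j$, and it is comparable to $-d^\eta$. By the choice of $K$, we have $\tilde\sigma_j<\tilde\sigma_i$ on $(3B_j\setminus2B_j)\cap B_i\cap\{d<d_0\}$. So $\sigma(z)=\max\{\tilde\sigma_j(z):z\in3B_j\}$ is psh on $\{d<d_0\}$ and has the required bounds. ∎

**Proposition 5.3.** *We have $|w_f|\le C\|f\|_p^{1/n}d^{\gamma}$ on $\Omega$.*

*Proof.* Assume $\|f\|_p=1$. Fix $\eta\in(\gamma,1)$, and take $\sigma$ and $d_0$ from Lemma 5.2. Put $s_k=2^{-k}d_0$ and
$$f_0=f\,\mathbf 1_{\{d>s_1\}},\qquad f_k=f\,\mathbf 1_{\{s_{k+1}<d\le s_k\}}\quad(k\ge1).$$
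By (2.1) and Lemma 5.1, $|w_{f_k}|\le Cs_k^\gamma$ for all $k\ge0$.

On $\{d<s_{k+1}\}$ we have $\mathrm{MA}(w_{f_k})=0$. Comparison on that set gives $w_{f_k}\ge Cs_k^{\gamma-\eta}\sigma$. Thus, on all of $\Omega$,
$$|w_{f_k}|\le Cs_k^\gamma\min\{1,(d/s_k)^\eta\}.$$
The series $\sum_k w_{f_k}$ converges uniformly, and its Monge–Ampère measure is at least $f\,dV$. By comparison,
$$|w_f|\le\sum_k|w_{f_k}|\le C\sum_{s_k\le d}s_k^\gamma+Cd^\eta\sum_{s_k>d}s_k^{\gamma-\eta}\le Cd^\gamma.\qquad∎$$

**Remark.** This section uses only that $\rho$ is continuous, vanishes on $\partial\Omega$, and has $\rho-|z|^2$ psh. By Propositions 5.3 and 4.1, for $p<\infty$ we get $w_f\in C^{2/(nq)}(\overline\Omega)$ on every $C^1$ domain with such a $\rho$, even one of infinite type.

## 6. Proof of Theorem A, and sharpness

By homogeneity, assume $\|\varphi\|_{C^\alpha}+\|f\|_p^{1/n}\le1$. We first check that in each case of the theorem
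$$|w_f|\le Cd^\beta. \tag{6.1}$$

* If $p=\infty$, comparison gives $\rho\le w_f\le0$. This suffices because $\beta\le2/m$.
* If $p<\infty$ and $\partial\Omega$ is $C^1$, use Proposition 5.3.
* If $p<\infty$ and $m<n$, we truncate the density, as in [HZ2]. For $1<r<p$ and $T>0$ we have $\|f\mathbf 1_{\{f>T\}}\|_r\le T^{1-p/r}$. So (2.1), used with exponent $r$, gives
$$|w_f|\le T^{1/n}|\rho|+CT^{(1-p/r)/n}.$$
At a given point, choose $T$ with $T^{p/(rn)}=d^{-2/m}$. Then $|w_f|\le Cd^{(2/m)(1-r/p)}$. As $r\downarrow1$, this exponent tends to $2/(mq)>\gamma$, so a fixed $r$ close to $1$ gives (6.1).

Next we use the barriers of [Li, HK, BKPZ]. For $\zeta\in\partial\Omega$ there is a real affine function $\ell_\zeta$ with
$$\ell_\zeta(\zeta)=\varphi(\zeta),\qquad|\nabla\ell_\zeta|\le A,\qquad|\varphi-\ell_\zeta|\le A|z-\zeta|^\alpha\ \text{ on }\partial\Omega,$$
where $A$ is uniform. Put
$$b_\zeta=-\big(|z-\zeta|^2-\rho\big)^{\alpha/2}.$$
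This is a convex increasing function of the psh function $\rho-|z-\zeta|^2$, so it is psh. It equals $-|z-\zeta|^\alpha$ on $\partial\Omega$, and $|b_\zeta|\le C|z-\zeta|^{\alpha/m}$ on $\overline\Omega$.

The comparison principle and the maximum principle give
$$\ell_\zeta+Ab_\zeta+w_f\le u\le\ell_\zeta-Ab_\zeta .$$
With (6.1), this bounds $|u|$ and yields $|u(z)-u(\zeta)|\le C|z-\zeta|^\beta$. Proposition 4.1, applied to $u/C$ with $C\ge1$, completes the proof of Theorem A. ∎

**Proposition 6.1 (sharpness).** *For $m\ge 2$, the $C^2$ convex domain $\Omega=\{|z_1|^2+|z'|^m<1\}$ satisfies $(P_m)$. On this domain:*

1. *there is $\varphi\in C^\alpha$ for which the solution with $f=0$ has no Hölder exponent above $\alpha/m$;*
2. *for each $b\in(\gamma,1)$ there are a smooth $\varphi$ and $f\in L^p$ for which the solution has no Hölder exponent above $b$.*

The obstruction in (2) is that of [Pl, GKZ]. We include a direct example for completeness.

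*Proof.* For $0<a\le1$ and $|\xi|<1$,
$$\partial_\xi\partial_{\bar\xi}\big[-(1-|\xi|^2)^a\big]=a(1-|\xi|^2)^{a-1}+a(1-a)|\xi|^2(1-|\xi|^2)^{a-2}\ge a.$$
So $\rho=\frac m2\big(|z'|^2-(1-|z_1|^2)^{2/m}\big)$ verifies $(P_m)$.

(1) The function $u=-(1-|z_1|^2)^{\alpha/m}$ is psh and depends only on $z_1$, so $\mathrm{MA}(u)=0$. Its boundary values are $-|z'|^\alpha\in C^\alpha$. At the point $(1,0)$ it has no exponent above $\alpha/m$.

(2) For a large integer $k$, put
$$G=|z_1|^2+\big(|z|^2-\tfrac14\big)_+^k,\qquad u=G^{b/2}.$$
The function $u$ is the $\ell^{2/b}$ norm of the pair of nonnegative psh functions $|z_1|^b$ and $(|z|^2-\frac14)_+^{kb/2}$. Hence it is psh. It is smooth near $\partial\Omega$, and it equals $|z_1|^b$ near $0$.

Where $G>0$, concavity of $x^{b/2}$ gives $u_{j\bar j}\le\frac b2G^{b/2-1}G_{j\bar j}$. Moreover $G_{1\bar1}\le C$, and $G_{j\bar j}\le CG^{1-2/k}$ for $j\ge2$. By Hadamard's inequality,
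$$\det(u_{i\bar j})\le CG^{c/2}\le C(1+|z_1|^c),\qquad c=nb-2-\frac{4(n-1)}k .$$
Since $b>\gamma$, we have $c>-2/p$ for large $k$. The determinant then lies in $L^p$. The set $\{G=0\}\subset\{z_1=0\}$ is pluripolar, so it carries no Monge–Ampère mass [BT]. ∎

## 7. Proof of Theorem B

Here $\gamma<1$. By Kołodziej's theorem [Ko1, Ko2], $u$ is continuous and $|u|\le C$.

We localize by a Kiselman–Legendre transform, as in [DD+]. We apply it to suprema over coordinate balls, in the spirit of [BK]. We use Kiselman's minimum principle [Ki] in the following form. If $\Psi(z,\zeta)$ is psh on the product of a ball and a half-plane $\{\operatorname{Re}\zeta<x_0\}$, and is independent of $\operatorname{Im}\zeta$, then $\inf_\zeta\Psi(z,\zeta)$ is psh.

Choose finitely many coordinate charts, each containing $\{|z|\le4\}$, whose unit balls cover $X$. In chart $j$ write $\omega=dd^cg_j$ with $g_j$ smooth. Then $u_j=u+g_j$ is psh, and the density of $\mathrm{MA}(u_j)$ has $L^p$ norm at most $C$. Put
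$$H(s)=s+\sup\{|u(x)-u(y)|:\operatorname{dist}(x,y)\le s\}.$$
The function $H$ is increasing and subadditive. So for small $s$ and $|z|\le3$,
$$\operatorname{osc}_{\overline B(z,s)}u_j\le C_1H(s),\qquad\text{with }C_1\ge1. \tag{7.1}$$

We shall choose a small $\varepsilon\in(0,1/4)$, then a large $K\ge1$, and then restrict to $s\le s_0(\varepsilon,K)<1/2$. The constants $C,C_1,\dots,C_4$ do not depend on $\varepsilon$, $K$ or $s$. Set
$$c=\varepsilon H(s)+Ks^\gamma .$$
Then $c\ge s$, and $c$ is as small as we wish when $\varepsilon$ and $s_0$ are small.

**Step 1: localization.** For $|z|\le3$ and $x\in X$, define
$$W_j(z)=\inf_{0<t\le s}\Big\{\max_{|\xi|\le t}u_j(z+\xi)+c\log\frac st\Big\},\qquad E_j=W_j-u_j,$$
$$E(x)=\inf_{0<t\le s}\Big\{\max_{\operatorname{dist}(x,y)\le t}u(y)-u(x)+c\log\frac st\Big\}.$$
Only values $t\ge s\exp(-C/c)$ matter. So the infima are attained and $W_j$ is continuous. The minimum principle, applied to $\max_{|\xi|\le1}u_j(z+\exp(\zeta)\xi)-c\operatorname{Re}\zeta$, shows that $W_j$ is psh.

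A coordinate ball of radius $t/C$ lies in the concentric geodesic ball of radius $t$, and the same holds with the roles exchanged. Replacing $t$ by $t/C$ costs $c\log C$. Also $g_j$ varies by at most $Cs\le Cc$ on these balls. Hence
$$|E_j-E|\le C_2c\quad\text{on }\{|z|\le3\}. \tag{7.2}$$

Put $a=C_2+1$. Choose $C_3$ with $C_3\omega\ge a\,dd^c|z|^2$ on $\{|z|\le 3\}$ in every chart, and put $\delta=C_3c$. We may assume $\delta\le1/2$. The functions
$$P_j=(1-\delta)W_j+\delta g_j-ac|z|^2$$
are psh, and
$$P_j-u_j=(1-\delta)E_j-\delta u-ac|z|^2. \tag{7.3}$$

Let $\Theta=\max_j\max_{|z|\le3}(P_j-u_j)$. A point with $2\le|z|\le3$ in chart $j$ lies in the unit ball of some chart $i$. At that point, (7.2) and (7.3) give
$$P_j-u_j\le P_i-u_i+2C_2c-3ac\le\Theta-c. \tag{7.4}$$
Fix a chart $j$ and a point $z_0$ at which $\Theta$ is attained. By (7.4), $|z_0|<2$.

**Step 2: application of Theorem C.** We claim that, if $K=K(\varepsilon)$ is large, then for every direction $e$,
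$$\Lambda_su_j(z_0)-u_j(z_0)\le c. \tag{7.5}$$

Put $Z=\Lambda_su_j-u_j$. By (7.1), $0\le Z\le C_1c/\varepsilon$. Let $\theta=\varepsilon/(4C_1)$, and consider on $U=\{|z|<3\}$ the continuous psh function
$$v=(1-\theta)(P_j-\Theta)+\theta(\Lambda_su_j-c/2).$$
It satisfies
$$v-u_j=(1-\theta)(P_j-u_j-\Theta)+\theta(Z-c/2). \tag{7.6}$$

For $|z|\ge2$, (7.4) shows that (7.6) is at most $-c/2+c/4<0$. So $D=\{u_j<v\}\Subset U$. The first term on the right of (7.6) is nonpositive everywhere, so $Z>c/2$ on $D$. By (4.2), $\Delta_ev\ge2\theta c/s^2$ on $D$.

Suppose (7.5) fails. Then $(v-u_j)(z_0)>\theta c/2$, and Theorem C gives $(\theta c)^{nq}\le Cs^2$. That is, $\theta c\le Cs^\gamma$. Since $c\ge Ks^\gamma$, this is impossible once $K>C/\theta$. This proves (7.5).

**Step 3: improvement of the modulus of continuity.** By (7.5) and (4.1), $M_{s/2}u_j(z_0)-u_j(z_0)\le Cc$ in every direction $e$. At points $|\xi|\le\varepsilon s$, the normalized Poisson kernel of the disc of radius $s/2$ differs from $1$ by at most $C\varepsilon$. Subharmonicity on complex lines and (7.1) therefore give
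$$u_j(z_0+\xi e)-u_j(z_0)\le Cc+C\varepsilon H(s)\le Cc\qquad(|\xi|\le\varepsilon s).$$
Taking $t=\varepsilon s$ in the definition of $W_j$, we get $E_j(z_0)\le c\,(\log(1/\varepsilon)+C)$.

Every $x\in X$ lies in the unit ball of some chart $i$, and $(P_i-u_i)(x)\le\Theta$. By (7.3), (7.2) and $\delta\le1/2$,
$$E(x)\le E_j(z_0)+Cc\le c\,\big(\log(1/\varepsilon)+C_4\big)=c\log(1/\kappa),\qquad\kappa:=\varepsilon\exp(-C_4).$$
If $t$ attains the infimum defining $E(x)$, then $c\log(s/t)\le E(x)$, so $t\ge\kappa s$. It follows that $u(y)-u(x)\le E(x)$ whenever $\operatorname{dist}(x,y)\le\kappa s$. Since $x$ is arbitrary,
$$H(\kappa s)\le\kappa s+\log(1/\kappa)\,\big(\varepsilon H(s)+Ks^\gamma\big).$$

Because $\gamma<1$ and $C_4$ is independent of $\varepsilon$, we can fix $\varepsilon$ so small that $\varepsilon\log(1/\kappa)\le\kappa^\gamma/2$. This fixes $K$ and $s_0$. The function $J(s)=s^{-\gamma}H(s)$ then satisfies
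$$J(\kappa s)\le\tfrac12J(s)+C'\qquad(0<s\le s_0),$$
where $C'$ depends only on $X,\omega,p$ and $\|f\|_p$. The bound on $|u|$ controls $J$ on $[\kappa s_0,s_0]$. By iteration, $J$ is bounded on $(0,s_0]$. This proves Theorem B. ∎
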